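\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\MM}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\TSP}{\operatorname{TSP}}
\newcommand{\tsp}{\operatorname{tsp}}
\newcommand{\mst}{\operatorname{mst}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ann}{\operatorname{Ann}}
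\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{One relation makes the planar lamplighter metrically universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A quotient of $\Z\wr\Z^2$ by a single relation is shown to contain every finite metric space with distortion arbitrarily close to $1$. So does a group generated by two rotations of the Euclidean plane. Thus a finitely generated metabelian group can fail to embed bi-Lipschitzly into every Banach space of finite cotype. Both examples come from a general criterion in terms of unitary characters. Wreath products alone cannot cause this behavior: they preserve an averaged form of negative type.
\end{abstract}

\maketitle

\section{Introduction}

Call a finitely generated group $G$ {\em universal} if each of its word metrics $d_G$ has the following property. For every finite metric space $(\MM,d_\MM)$, every $\e>0$ and every sufficiently large $R$, there is $f:\MM\to G$ such that
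\begin{equation}\label{eq:universal}
\forall a,b\in\MM,\qquad R\,d_\MM(a,b)\le d_G\big(f(a),f(b)\big)\le(1+\e)R\,d_\MM(a,b).
\end{equation}

\begin{theorem}\label{thm:main}
The following two metabelian groups are universal.
\begin{enumerate}
\item The quotient of $\Z\wr\Z^2$ in which each lamp generator equals the sum of its four neighbors,
$$
\Lambda=\Big(\Z[x^{\pm1},y^{\pm1}]\big/\big(x+x^{-1}+y+y^{-1}-1\big)\Big)\rtimes\Z^2 .
$$
\item The group generated by the rotations $z\mapsto az$ and $z\mapsto b(z-1)+1$ of $\C$, where $a=e^{i}$ and $b=(2a-1)/(2-a)$.
\end{enumerate}
\end{theorem}

The standard notions that we use are collected in Section~\ref{sec:notation}.

Naor and Peres~\cite{NP11} asked whether $\Z_2\wr\Z^2$ embeds bi-Lipschitzly into $L_1$. Antonelli, Caputo, Cavallucci, Nalon, Naor and Wald~\cite{ACCNNW} showed that its word metric is not even comparable to a conditionally negative definite (CND) kernel. This was the first such metabelian group, and the first such group that had not been designed for the purpose. Their argument gives $n$-point subsets with $L_1$ distortion $\gtrsim\log\log n$, and it does not address snowflakes of exponent less than $1/2$.

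It is natural to ask how far this failure can go among metabelian groups. By Theorem~\ref{thm:main}, it goes as far as it can in any metric space. Indeed, every universal group $G$ has the following properties.
\begin{itemize}
\item $G$ embeds bi-Lipschitzly into a Banach space $X$ if and only if $X$ has no finite cotype. A space that contains all finite metric spaces with bounded distortion has no finite cotype~\cite{MN08}, and a space without finite cotype contains every locally finite metric space~\cite{BL08}.
\item The worst $L_1$ distortion of an $n$-point subset of $G$ has order $\log n$, the largest possible~\cite{Bou85,LLR95}. For every $0<\theta\le1$, the snowflake $(G,d_G^\theta)$ has $n$-point subsets of Euclidean distortion $\gtrsim(\log n)^\theta$. Both lower bounds follow by applying~\eqref{eq:universal} to expanders.
\item Every asymptotic cone of $G$ contains every separable metric space isometrically. To see this, apply~\eqref{eq:universal} to slowly growing initial segments of a dense sequence, with $\e\to0$ and the first point sent to the identity. Then pass to the ultralimit, which is complete.
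\end{itemize}

Amenable groups with very poor embeddings were constructed in~\cite{Aus11,OO13,BE17,BZ21}, by building a prescribed infinite family of finite pieces into the group. The closest precedent is due to Brieussel and Zheng~\cite{BZ21}, who use $\ell_\infty$ grids and metric cotype in solvable groups of derived length $3$. Derived length $2$ is the least possible, since finitely generated abelian groups embed into Hilbert space.

Theorem~\ref{thm:main} is a special case of the following criterion. Let $M$ be an abelian normal subgroup of a finitely generated group $G$, with $Q=G/M$ abelian. Conjugation makes $M$ a module over $\Z[Q]$. Extend each character $\chi\in\widehat Q=\Hom(Q,\T)$ linearly to $\Z[Q]$, and define the {\em unitary support} of $M$ by
\begin{equation}\label{eq:E}
E=\big\{\chi\in\widehat Q:\ \chi(p)=0\text{ for every }p\in\Ann(M)\big\}.
\end{equation}

\begin{theorem}\label{thm:criterion}
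If $E$ is not a finite (possibly empty) union of cosets of closed subgroups of $\widehat Q$, then $G$ is universal.
\end{theorem}

For $\Lambda$ we have $E=\{(e^{i\alpha},e^{i\beta}):2\cos\alpha+2\cos\beta=1\}$. This set is infinite, and neither coordinate takes the value $-1$ on it. On an infinite coset of a closed subgroup of $\T^2$, one of the coordinates takes every value. So $E$ contains no infinite coset, and the first part of Theorem~\ref{thm:main} follows. The second part is contained in Corollary~\ref{cor:rotations} below.

\subsection{On the proof of Theorem~\ref{thm:criterion}}\label{sec:outline}
Fix a finite symmetric generating set $S$ of $G$, with word length $|\cdot|$, and write $M$ additively. The stable seminorm
\begin{equation}\label{eq:stable}
\|m\|=\lim_{N\to\infty}\frac{|Nm|}{N}\qquad(m\in M)
\end{equation}
extends to $M\otimes\R$. Let $X$ be the associated Banach space, and let $X_\C$ be its complexification. Passing to $X$ discards the cost of moving the lamplighter, which is the source of the obstruction in~\cite{ACCNNW}. For $\Lambda$, what remains is a quotient of $\ell_1(\Z^2)$ in which only frequencies on the curve $E$ survive. We will show that $X$ has no finite cotype.

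For $\chi_1,\dots,\chi_n\in\widehat Q$ and $k\in\{-1,0,1\}^n$, write $\chi^k=\prod_j\chi_j^{k_j}$ and $\sigma(k)=\sum_jk_j$. Let $K_n$ consist of those $k\in\{-1,0,1\}^n$ with $\sigma(k)=1$ that are not standard basis vectors. We call $\chi_1,\dots,\chi_n\in E$ {\em $E$-independent} if they are distinct and
\begin{equation}\label{eq:independent}
\forall k\in K_n,\qquad \chi^k\notin E .
\end{equation}
This is impossible for three characters that lie in a coset contained in $E$. Given $v\in M$ and $\delta>0$, we call $\chi\in E$ {\em $(v,\delta)$-visible} if there is an additive map $\f:M\to\C$ such that
\begin{equation}\label{eq:visible}
|\f(v)|\ge\delta,\qquad\text{and}\qquad \f(q\cdot m)=\chi(q)\f(m),\quad|\f(m)|\le|m|\quad\text{for all }q\in Q,\ m\in M .
\end{equation}

The algebraic half of the argument is proved in Section~\ref{sec:algebra}.

\begin{proposition}\label{prop:algebra}
Under the assumption of Theorem~\ref{thm:criterion}, there are $v\in M$ and $\delta>0$ such that for every $n\in\N$ one can find $n$ characters that are $E$-independent and $(v,\delta)$-visible.
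\end{proposition}

The analytic half is proved in Section~\ref{sec:riesz}.

\begin{proposition}\label{prop:riesz}
If there are $n$ characters that are $E$-independent and $(v,\delta)$-visible, then complex $\ell_\infty^n$ embeds linearly into $X_\C$ with distortion at most $5\|v\|/\delta$.
\end{proposition}

The reason is that any linear combination of these characters with coefficients in the unit disc can be completed to a function of bounded mean modulus by adding frequencies of the form $\chi^k$, $k\in K_n$. By~\eqref{eq:independent}, the added frequencies vanish in $X_\C$. The completion is an averaged Riesz product, a classical device in the theory of Sidon sets~\cite{Dru70}. The idea of finding $\ell_\infty^n$ in a quotient of $\ell_1$ in which higher-order terms disappear has a precedent in Bourgain's work on transportation cost over Hamming cubes~\cite{Bou86}.

Theorem~\ref{thm:criterion} now follows quickly. By the two propositions, $X_\C\cong X\oplus X$ has no finite cotype, so neither does $X$. By the Maurey--Pisier theorem~\cite{MP76}, $X$ contains real $\ell_\infty^n$ with distortion arbitrarily close to $1$, for every $n$. A finite metric space $\MM$ embeds isometrically into $\ell_\infty^{|\MM|}$, and the image of $M\otimes\Q$ is dense in $X$. After clearing denominators we obtain $D>0$ and $\{m_a\}_{a\in\MM}\subseteq M$ such that
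$$
D\,d_\MM(a,b)<\|m_a-m_b\|<(1+\e)D\,d_\MM(a,b)\qquad\text{for all distinct }a,b\in\MM .
$$
By~\eqref{eq:stable}, the map $f(a)=\lfloor R/D\rfloor m_a$ satisfies~\eqref{eq:universal} for all large $R$. The generating set $S$ was arbitrary, so $G$ is universal.

\subsection{Further results and questions}
The relation that defines $\Lambda$ cannot be omitted. To explain this, for a metric space $(\MM,d)$ let $\gamma(\MM)$ be the least $\gamma\in[0,\infty]$ such that
\begin{equation}\label{eq:gamma}
\E\big[d(x_i,x_{i'})\big]\le\frac{\gamma}{1-\lambda_2}\,\E\big[d(x_i,x_j)\big]
\end{equation}
for every reversible Markov chain on a finite set $V$ with second eigenvalue $\lambda_2<1$, and every $\{x_i\}_{i\in V}\subseteq\MM$. Here $(i,j)$ is one stationary step of the chain, and $i'$ is an independent copy of $i$.

CND metrics have $\gamma\le1$. By a standard duality (see~\cite{Rab08,Nao21}), which we will not need, $\gamma(\MM)<\infty$ says that every finite weighted subset of $\MM$ carries a CND kernel that is at most $d$ pointwise and comparable to $d$ on average. If $\gamma(\MM)<\infty$, then bounded degree expanders on $n$ vertices need distortion $\gtrsim(\log n)/\gamma(\MM)$ in $\MM$. In particular, a universal group has $\gamma=\infty$.

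By~\cite{ACCNNW}, wreath products do not preserve comparability to a CND kernel. They do preserve its averaged version.

\begin{theorem}\label{thm:wreath}
Any two nontrivial finitely generated groups $L,H$ satisfy $\gamma(L\wr H)\lesssim\gamma(L)+\gamma(H)$.
\end{theorem}

Thus $\gamma$ is finite for $\Z_2\wr\Z^2$ and for $\Z\wr\Z^2$. By induction it is also finite for all free solvable groups of finite rank, because the Magnus embedding is bi-Lipschitz~\cite{Sal15,Vas12}.

For $p\in\Z[\Z^d]$, let $G_p=(\Z[\Z^d]/(p))\rtimes\Z^d$. Its unitary support is the zero set of $p$ in $\T^d$. The next result shows that imposing a relation is not enough by itself.

\begin{theorem}\label{thm:expansive}
If $p$ has no zeros in $\T^d$, then $\gamma(G_p)<\infty$.
\end{theorem}

For example, take $p=x+x^{-1}+y+y^{-1}-t$ with $t\in\N$. The argument given for $\Lambda$ shows that $G_p$ is universal when $t\in\{1,2,3\}$, while $\gamma(G_p)<\infty$ when $t\ge5$. For groups of rotations we obtain the following dichotomy.

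\begin{corollary}\label{cor:rotations}
Suppose that $a,b\in\T$ and that $a^kb^\ell$ is transcendental for every $(k,\ell)\in\Z^2\smallsetminus\{0\}$. Let $G$ be generated by $z\mapsto az$ and $z\mapsto b(z-1)+1$. If $a,b$ are algebraically independent over $\Q$, then $\gamma(G)<\infty$. Otherwise $G$ is universal.
\end{corollary}

In the second part of Theorem~\ref{thm:main} we have $|b|=1$, and $a=e^i$ is transcendental by Lindemann's theorem. Each nontrivial monomial $a^kb^\ell$ is a nonconstant rational function of $a$ with rational coefficients, hence is transcendental. So Corollary~\ref{cor:rotations} applies.

These results are not a full classification. We do not claim that the condition in Theorem~\ref{thm:criterion} is necessary, and we do not answer the following questions.

\begin{question}
Is $G_p$ universal when $p=x+x^{-1}+y+y^{-1}-4$, whose zero set in $\T^2$ is a single point?
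\end{question}

\begin{question}
Is there a finitely presented metabelian group that is universal?
\end{question}

\section{Notation and terminology}\label{sec:notation}

We write $\T$ for the unit circle in $\C$, and $A\lesssim B$ if $A\le CB$ for a universal constant $C$. A map between metric spaces has distortion at most $D$ if, after rescaling, it contracts no distance and expands none by more than a factor of $D$. A symmetric kernel that vanishes on the diagonal is CND if it is the squared distance of a map into Hilbert space. The form of the Maurey--Pisier theorem that we use is this: a real Banach space without finite Rademacher cotype contains $\ell_\infty^n$ linearly with distortion $1+\e$, for all $n\in\N$ and $\e>0$.

The limit in~\eqref{eq:stable} exists by subadditivity. Since $M$ is abelian, it defines a subadditive function with $\|km\|=|k|\,\|m\|$ for $k\in\Z$. It therefore extends uniquely to a seminorm on $M\otimes\R$, and $X$ is the completion of the quotient by the null vectors. We norm $X_\C=X\oplus iX$ by $\|z\|=\sup_{\omega\in\T}\|\operatorname{Re}(\omega z)\|$.

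Conjugation by $g$ changes word length by at most $2|g|$, so $Q$ acts isometrically on $X$. Hence $X_\C$ is a module over $\C[Q]$, it is annihilated by $\Ann(M)$, and
\begin{equation}\label{eq:module}
\forall h\in\C[Q],\ \forall z\in X_\C,\qquad\|h\cdot z\|\le\|h\|_{\ell_1(Q)}\|z\| .
\end{equation}
We identify $\C[Q]$ with the finitely supported functions on $Q$ under convolution.

For a finite subset $A$ of a metric space and points $x,y$, let $\TSP(A;x,y)$ be the least length of a sequence of points that starts at $x$, includes all of $A$, and ends at $y$. Elements of $L\wr H$ are pairs $(\psi,x)$, where $\psi:H\to L$ is finitely supported and $x\in H$. Word metrics on $L$ and $H$ induce the standard word metric
\begin{equation}\label{eq:wreath}
d_{L\wr H}\big((\psi,x),(\psi',y)\big)=\sum_{u\in H}d_L\big(\psi(u),\psi'(u)\big)+\TSP\big(\{\psi\ne\psi'\};x,y\big).
\end{equation}
Finiteness of $\gamma$ is a bi-Lipschitz invariant that passes to subsets, so for groups it does not depend on the generating set. Every metric space with at least two points has $\gamma\ge1$.

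\section{Proof of Proposition~\ref{prop:algebra}}\label{sec:algebra}

We first show that nontrivial characters in $E$ are visible. Write $[t,g]=tgt^{-1}g^{-1}$. This lies in $M$ for all $t,g\in G$, because $Q$ is abelian. We also regard characters of $Q$ as characters of $G$.

\begin{lemma}\label{lem:visible}
If $\chi\in E$ and $t\in S$ satisfy $\chi(t)\ne1$, then $\chi$ is $\big([t,s],|\chi(t)-1|\big)$-visible for some $s\in S$.
\end{lemma}

\begin{proof}
Since $G$ is finitely generated and $Q$ is finitely presented, $M$ is a finitely generated $\Z[Q]$-module. The kernel $\mathfrak p$ of $\chi:\Z[Q]\to\C$ is a prime ideal that contains $\Ann(M)$, so the localization $M_{\mathfrak p}$ is nonzero. By Nakayama's lemma, $M\otimes_{\Z[Q]}\kappa\ne0$, where $\kappa$ is the fraction field of $\Z[Q]/\mathfrak p$. The character $\chi$ embeds $\kappa$ into $\C$. Taking a nonzero $\kappa$-linear functional, we get a nonzero additive map $\f_0:M\to\C$ with $\f_0(q\cdot m)=\chi(q)\f_0(m)$.

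Define $\beta(g)=\f_0([t,g])$ for $g\in G$. The identity $[t,gh]=[t,g]\cdot g[t,h]g^{-1}$ gives
$$
\beta(gh)=\beta(g)+\chi(g)\beta(h).
$$
Choose $s\in S$ that maximizes $|\beta(s)|$. Since $|\chi|=1$, we have $|\beta(g)|\le|\beta(s)|\,|g|$ for every $g\in G$. On $M$ we have $\beta=(\chi(t)-1)\f_0$, which is not identically zero. So $\beta(s)\ne0$, and $\f=\beta|_M/\beta(s)$ is additive, equivariant, and satisfies $|\f(m)|\le|m|$. Finally,
$$
\f([t,s])=\frac{(\chi(t)-1)\f_0([t,s])}{\beta(s)}=\chi(t)-1. \qedhere
$$
\end{proof}

We now work in the complex algebraic group $\Hom(Q,\C^*)$, whose coordinate ring is $\C[Q]$. Let $W$ be the Zariski closure of $E$. By~\eqref{eq:E} we have $W\cap\widehat Q=E$. A coset of a Zariski closed subgroup meets $\widehat Q$ in the empty set or in a coset of a closed subgroup of $\widehat Q$. By our assumption, then, some irreducible component $W_0$ of $W$ is not a coset of a Zariski closed subgroup. In particular $W_0$ is not a point. As $E$ is dense in $W$, the set $E\cap W_0=\widehat Q\cap W_0$ is dense in $W_0$.

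\begin{lemma}\label{lem:dense}
There are $v\in M$ and $\delta>0$ for which the set $Y$ of $(v,\delta)$-visible characters in $E\cap W_0$ is Zariski dense in $W_0$.
\end{lemma}

\begin{proof}
The set $\widehat Q\cap W_0$ is a real algebraic subset of $\C^S$. It is therefore a finite union of connected real analytic submanifolds~\cite[Proposition~2.9.10]{BCR98}. Since $W_0$ is irreducible, one of them, say $C$, is Zariski dense in $W_0$. As $W_0$ is not a point, $C$ contains a nontrivial character. So there are $t\in S$ and $\delta>0$ such that
$$
U=\{\chi\in C:\ |\chi(t)-1|>\delta\}
$$
is a nonempty relatively open subset of $C$. By analytic continuation, an element of $\C[Q]$ that vanishes on $U$ vanishes on $C$. Hence $U$ is Zariski dense in $W_0$.

By Lemma~\ref{lem:visible}, $U$ is covered by the finitely many sets of $([t,s],\delta)$-visible characters, $s\in S$. By irreducibility, one of these meets $U$ in a dense subset of $W_0$.
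\end{proof}

Fix $n\in\N$ and $k\in K_n$. We claim that
\begin{equation}\label{eq:proper}
Z_k=\big\{(\chi_1,\dots,\chi_n)\in W_0^n:\ \chi^k\in W\big\}
\end{equation}
is a proper Zariski closed subset of $W_0^n$. Suppose instead that $Z_k=W_0^n$. The closure of $\{\chi^k:(\chi_1,\dots,\chi_n)\in W_0^n\}$ is then an irreducible subset of $W$. It contains $W_0$, as one sees by taking all the $\chi_j$ equal and using $\sigma(k)=1$. Since $W_0$ is a component of $W$, this closure equals $W_0$.

The vector $k$ has at least two entries equal to $1$ and at least one entry equal to $-1$. Place arbitrary $\alpha,\alpha',\alpha''\in W_0$ in three such positions, and place $\alpha$ in all the other positions, whose exponents sum to zero. We find that $\alpha\alpha'(\alpha'')^{-1}\in W_0$. A nonempty set that is closed under this operation is a coset of a subgroup. This contradicts the choice of $W_0$, and the claim follows.

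The sets $\{\chi_j=\chi_l\}$ with $j\ne l$ are also proper closed subsets of $W_0^n$. The variety $W_0^n$ is irreducible, and $Y^n$ is dense in it by Lemma~\ref{lem:dense}. So some point of $Y^n$ avoids all these sets and all the $Z_k$ with $k\in K_n$. Its coordinates are $E$-independent and $(v,\delta)$-visible.\qed

\section{Proof of Proposition~\ref{prop:riesz}}\label{sec:riesz}

Let $\chi_1,\dots,\chi_n$ be the given characters, and let $\f_1,\dots,\f_n$ be the corresponding maps in~\eqref{eq:visible}. Since $Q$ is finitely generated and abelian, there are finitely supported probability measures $\{\mu_N\}_{N\in\N}$ on $Q$ with $\|q*\mu_N-\mu_N\|_{\ell_1(Q)}\to0$ for every $q\in Q$. It follows that
\begin{equation}\label{eq:mean}
\forall\eta\in\widehat Q\smallsetminus\{1\},\qquad\lim_{N\to\infty}\sum_{q\in Q}\eta(q)\mu_N(q)=0 .
\end{equation}
For $\eta\in\widehat Q$ define
$$
v_N(\eta)=(\overline\eta\mu_N)\cdot v=\sum_{q\in Q}\overline{\eta(q)}\,\mu_N(q)\;q\cdot v\ \in X_\C .
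$$
We will show that $z\mapsto\sum_jz_jv_N(\chi_j)$ is the required embedding when $N$ is large. In what follows $n$ is fixed, and $o(1)$ denotes a quantity that tends to $0$ as $N\to\infty$, uniformly over $z\in\C^n$ with $\|z\|_\infty=1$.

\smallskip
{\em Frequencies outside $E$ disappear.} We claim that
\begin{equation}\label{eq:vanish}
\forall\eta\in\widehat Q\smallsetminus E,\qquad\lim_{N\to\infty}\|v_N(\eta)\|=0 .
\end{equation}
Choose $p\in\Ann(M)$ with $\eta(p)\ne0$. For $q\in Q$ we have $q*(\overline\eta\mu_N)=\eta(q)\,\overline\eta\,(q*\mu_N)$. Therefore
$$
\big\|p*(\overline\eta\mu_N)-\eta(p)\,\overline\eta\mu_N\big\|_{\ell_1(Q)}\longrightarrow0 .
$$
Since $p*(\overline\eta\mu_N)$ annihilates $v$, \eqref{eq:vanish} follows from~\eqref{eq:module}.

\smallskip
{\em The upper bound.} Fix $z\in\C^n$ with $\|z\|_\infty=1$. For $\omega\in\T$, consider the nonnegative function on $Q$ given by
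$$
R_\omega=\prod_{j=1}^n\Big(1+\operatorname{Re}\big(\omega z_j\overline{\chi_j}\big)\Big)=\sum_{k\in\{-1,0,1\}^n}c_k\,\omega^{\sigma(k)}\,\overline{\chi^k},\qquad c_k=\prod_{j:\,k_j=1}\frac{z_j}{2}\prod_{j:\,k_j=-1}\frac{\overline{z_j}}{2}.
$$
Integrating with respect to the uniform probability measure on $\T$, define
\begin{equation}\label{eq:P}
P=2\int_\T\overline\omega R_\omega\,d\omega=\sum_{j=1}^nz_j\overline{\chi_j}+2\sum_{k\in K_n}c_k\overline{\chi^k}.
\end{equation}
Since $R_\omega\ge0$, we have the pointwise bound
\begin{equation}\label{eq:Pbound}
|P|\le2\int_\T R_\omega\,d\omega=2\sum_{k:\,\sigma(k)=0}c_k\overline{\chi^k}.
\end{equation}

We next check that $\chi^k\ne1$ whenever $\sigma(k)=0$ and $k\ne0$. Choose $j$ with $k_j=-1$, and let $k'$ be obtained from $k$ by changing that entry to $0$. Then $\sigma(k')=1$. If $\chi^k=1$, then $\chi^{k'}=\chi_j\in E$. By~\eqref{eq:independent}, $k'$ must be a standard basis vector, so $\chi_l=\chi_j$ for some $l\ne j$. This is impossible because the characters are distinct.

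Consequently, \eqref{eq:mean} and~\eqref{eq:Pbound} give $\|P\mu_N\|_{\ell_1(Q)}\le2+o(1)$. By~\eqref{eq:P},
$$
\sum_{j=1}^nz_jv_N(\chi_j)=(P\mu_N)\cdot v-2\sum_{k\in K_n}c_kv_N(\chi^k).
$$
The last sum is $o(1)$ by~\eqref{eq:independent} and~\eqref{eq:vanish}. Thus~\eqref{eq:module} yields
\begin{equation}\label{eq:upper}
\Big\|\sum_{j=1}^nz_jv_N(\chi_j)\Big\|\le2\|v\|+o(1).
\end{equation}

\smallskip
{\em The lower bound.} Applying~\eqref{eq:visible} to large multiples of $m$ gives $|\f_l(m)|\le\|m\|$. So $\f_l$ extends to a real linear map $X\to\C$ of norm at most $1$, and then to a complex linear functional on $X_\C$ of norm at most $2$. By equivariance and~\eqref{eq:mean},
$$
\f_l\big(v_N(\chi_j)\big)=\f_l(v)\sum_{q\in Q}\chi_l(q)\overline{\chi_j(q)}\,\mu_N(q)=\f_l(v)\mathbf 1_{\{j=l\}}+o(1).
$$
Choosing $l$ with $|z_l|=1$, we conclude that
\begin{equation}\label{eq:lower}
\Big\|\sum_{j=1}^nz_jv_N(\chi_j)\Big\|\ge\frac\delta2-o(1).
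\end{equation}
For large $N$, the ratio of the bounds~\eqref{eq:upper} and~\eqref{eq:lower} is at most $5\|v\|/\delta$.\qed

\section{Proof of Theorem~\ref{thm:wreath}}\label{sec:wreath}

The main point is an inequality for the traveling salesman term in~\eqref{eq:wreath}. It needs no assumption on the base space. Fix a metric space $H$ and a point $o\in H$, and write $\tsp(A)=\TSP(A;o,o)$. This set function is monotone and subadditive. If $\mst(A)$ is the length of a minimum spanning tree of $A\cup\{o\}$, then $\mst(A)\le\tsp(A)\le2\mst(A)$.

We use the cost shares of~\cite{KS96,JV01}. For $r\ge0$, join two points of $A\cup\{o\}$ if their distance is at most $r$, and let $C_r(u,A)$ be the connected component of $u\in A$. Define
$$
\xi(u,A)=\int_0^\infty\frac{\mathbf 1_{\{o\notin C_r(u,A)\}}}{|C_r(u,A)|}\,dr,
$$
and set $\xi(u,A)=0$ when $u\notin A$. Summed over $u$, the integrand is the number of components minus one. So Kruskal's algorithm gives $\sum_u\xi(u,A)=\mst(A)$. Components can only grow when points are added. Hence, for $A\subseteq B$,
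\begin{equation}\label{eq:shares}
\forall u\in A,\quad\xi(u,B)\le\xi(u,A),\qquad\text{and therefore}\qquad\sum_{u\in A}\xi(u,B)\le\tsp(A).
\end{equation}

\begin{proposition}\label{prop:tsp}
Consider a reversible Markov chain on a finite set $V$ with $\lambda_2\le1/8$. Let $\{\psi_i\}_{i\in V}$ be functions from $H$ to an arbitrary set such that each $D_{ij}=\{\psi_i\ne\psi_j\}$ is finite. Then
$$
\E\big[\tsp(D_{ii'})\big]\le27\,\E\big[\tsp(D_{ij})\big].
$$
\end{proposition}

\begin{proof}
Write $\tau=\E[\tsp(D_{ij})]$. Let $K$ be the finite set of those $u\in H$ at which no value of $\psi_i(u)$ has probability at least $7/8$. For $u\notin K$, let $\psi_*(u)$ be the most likely value, and define
$$
A_i=\{u\notin K:\ \psi_i(u)\ne\psi_*(u)\}.
$$
Then $D_{ii'}\subseteq K\cup A_i\cup A_{i'}$ and $A_i\triangle A_j\subseteq D_{ij}$.

If $u\in K$, then $\Pr[u\in D_{ii'}]\ge1/8$. The discrete metric is CND, so the spectral gap gives $\Pr[u\in D_{ij}]\ge7/64$. By~\eqref{eq:shares},
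$$
\frac7{64}\mst(K)\le\E\Big[\sum_{u\in K\cap D_{ij}}\xi(u,K)\Big]\le\tau .
$$
Hence $\tsp(K)\le19\tau$.

To treat the sets $A_i$, consider the overlap $\Omega_{ij}=\sum_u\min\{\xi(u,A_i),\xi(u,A_j)\}$. Using both parts of~\eqref{eq:shares},
\begin{equation}\label{eq:overlap}
\Omega_{ij}\ge\sum_{u\in A_i\cap A_j}\xi(u,A_i\cup A_j)\ge\mst(A_i\cup A_j)-\tsp(A_i\triangle A_j)\ge\frac12\tsp(A_i)-\tsp(D_{ij}).
\end{equation}
On the other hand, for $u\in H$ and $s>0$ the set $U=\{i\in V:\xi(u,A_i)>s\}$ has stationary measure $\pi(U)\le1/8$. Since $\lambda_2\le1/8$,
$$
\Pr[i\in U\text{ and }j\in U]\le\pi(U)^2+\frac18\pi(U)\le\frac14\pi(U).
$$
Integrating over $s$ and summing over $u$ gives $\E[\Omega_{ij}]\le\frac14\E[\mst(A_i)]\le\frac14\E[\tsp(A_i)]$. Together with~\eqref{eq:overlap}, this shows that $\E[\tsp(A_i)]\le4\tau$. Subadditivity now gives $\E[\tsp(D_{ii'})]\le19\tau+8\tau$.
\end{proof}

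To deduce Theorem~\ref{thm:wreath}, fix a chain as in~\eqref{eq:gamma} and points $g_i=(\psi_i,x_i)\in L\wr H$. Set
$$
\Delta=\frac{\E[d_{L\wr H}(g_i,g_j)]}{1-\lambda_2}.
$$
Applying~\eqref{eq:gamma} in $L$ at each site shows that $\E[\sum_ud_L(\psi_i(u),\psi_{i'}(u))]\le\gamma(L)\Delta$. Applying it in $H$ gives a point $o\in\{x_i\}_{i\in V}$ with $\E[d_H(x_i,o)]\le\gamma(H)\Delta$. For every finite $A\subseteq H$ and all $x,y\in H$,
\begin{equation}\label{eq:root}
\big|\TSP(A;x,y)-\tsp(A)\big|\le d_H(x,o)+d_H(y,o).
\end{equation}

Run the lazy version of the chain for $\lceil5/(1-\lambda_2)\rceil\le7/(1-\lambda_2)$ steps, and let $(i,j^*)$ be the initial and final states. This defines a reversible chain with the same stationary measure and with second eigenvalue at most $e^{-5/2}<1/8$. By the triangle inequality, $\E[d_{L\wr H}(g_i,g_{j^*})]\le7\Delta$. Proposition~\ref{prop:tsp} and two uses of~\eqref{eq:root} give
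$$
\E\big[\TSP(D_{ii'};x_i,x_{i'})\big]\le2\gamma(H)\Delta+27\big(7\Delta+2\gamma(H)\Delta\big).
$$
Since $\gamma(H)\ge1$, the theorem follows from~\eqref{eq:wreath}.\qed

\section{Proof of Theorem~\ref{thm:expansive}}\label{sec:expansive}

We will embed $G_p$ randomly into a lamplighter group, using the homoclinic coding of expansive algebraic actions~\cite{LS99}. In this section $C_p$ denotes constants that depend only on $p$. Since $G_p$ is a quotient of $\Z\wr\Z^d$, formula~\eqref{eq:wreath} gives
\begin{equation}\label{eq:quotient}
d_{G_p}\big((m,x),(m',y)\big)=\min\big\{\|f\|_1+\TSP(\supp f;x,y):\ f\in\Z[\Z^d]\text{ represents }m'-m\big\}.
\end{equation}

The function $1/p$ is smooth on $\T^d$. So $p$ has a convolution inverse $w:\Z^d\to\R$ with
\begin{equation}\label{eq:decay}
\sum_{u\in\Z^d}|w(u)|\big(1+2\|u\|_1\big)<\infty .
\end{equation}
If $f$ represents $m$, define $\Phi(m):\Z^d\to\R/\Z$ to be $w*f$ modulo $1$. This is well defined and additive in $m$, and $\Phi(m)$ tends to $0$ at infinity. Fix an integer $k\ge\max\{2,\|p\|_1\}$. For $\theta$ uniform in $(0,1)$, define
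$$
F_\theta(m,x)=\big(\lfloor k\Phi(m)+\theta\rfloor\bmod k,\ x\big)\in\Z_k\wr\Z^d ,
$$
where $\Z_k$ carries the discrete metric.

Fix $g=(m,x)$ and $g'=(m',y)$. Let $f$ attain the minimum in~\eqref{eq:quotient}, and let $D$ be the set of sites at which the lamps of $F_\theta(g)$ and $F_\theta(g')$ differ. The distance between these two images is $|D|+\TSP(D;x,y)$.

We have $\Pr[u\in D]\le k|(w*f)(u)|$. Add to a tour of $\supp f$ one excursion for each point of $D$. By~\eqref{eq:decay},
\begin{align}\label{eq:stoch upper}
\begin{split}
\E_\theta\big[|D|+\TSP(D;x,y)\big]&\le\TSP(\supp f;x,y)+k\sum_{u,u'\in\Z^d}|f(u')|\,|w(u-u')|\big(1+2\|u-u'\|_1\big)\\
&\le C_p\,d_{G_p}(g,g').
\end{split}
\end{align}

Conversely, let $h:\Z^d\to[-1/2,1/2)$ be the lift of $\Phi(m'-m)$. Then $|h|<1/k$ outside $D$. The function $h-w*f$ is integer valued and tends to $0$ at infinity, so it is finitely supported. Therefore
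$$
f'=p*h=f+p*(h-w*f)
$$
belongs to $\Z[\Z^d]$ and represents $m'-m$. It satisfies $|f'|\le\|p\|_1/2$ everywhere. Outside $D+\supp p$ it satisfies $|f'|<\|p\|_1/k\le1$, so it vanishes there. Using $f'$ in~\eqref{eq:quotient}, we get for every $\theta$ that
\begin{equation}\label{eq:stoch lower}
d_{G_p}(g,g')\le C_p\big(|D|+\TSP(D;x,y)\big).
\end{equation}

The metrics of $\Z_k$ and $\Z^d$ are CND, so $\gamma(\Z_k\wr\Z^d)\lesssim1$ by Theorem~\ref{thm:wreath}. Apply~\eqref{eq:gamma} to the images of a configuration under $F_\theta$, and average over $\theta$. By~\eqref{eq:stoch upper} and~\eqref{eq:stoch lower}, this gives $\gamma(G_p)\le C_p$.\qed

\section{Proof of Corollary~\ref{cor:rotations}}\label{sec:rotations}

Let $M$ be the subgroup of translations in $G$. The numbers $a,b$ are multiplicatively independent, so $Q=G/M\cong\Z^2$. An element $P\in\Z[x^{\pm1},y^{\pm1}]=\Z[Q]$ acts on $M\subseteq\C$ as multiplication by $P(a,b)$. The commutator of the two generators is the translation by $(a-1)(1-b)\ne0$. Thus
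$$
\Ann(M)=\{P:\ P(a,b)=0\}.
$$

Suppose first that $a,b$ are algebraically independent. An element of the kernel of the natural map from the free metabelian group of rank $2$ onto $G$ has trivial rotational part, so it lies in the commutator subgroup. It is therefore obtained by applying some $P\in\Z[Q]$ to the commutator of the generators. Then $P(a,b)=0$, so $P=0$. Hence $G$ is free metabelian. By~\cite{Sal15,Vas12} it embeds bi-Lipschitzly into $\Z^2\wr\Z^2$, and $\gamma(G)<\infty$ by Theorem~\ref{thm:wreath}.

Suppose next that $P(a,b)=0$ for some $P\ne0$. Then $(a,b)\in E\ne\T^2$. By Theorem~\ref{thm:criterion}, it suffices to show that $E$ is not a finite union of cosets. If it were, it would be a finite union of points and of circles $\{x^ky^\ell=c\}$ with $\gcd(k,\ell)=1$.

Assume that $(a,b)$ lies on such a circle. After a monomial change of variables whose first coordinate is $x^ky^\ell$, the polynomial $P(c,\cdot)$ vanishes identically. Thus $c=a^kb^\ell$ is a root of a nonzero integer polynomial, contrary to our assumption.

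Otherwise $(a,b)$ is an isolated point of $E$. In terms of real and imaginary parts, $E$ is cut out by finitely many polynomials with rational coefficients, and some box with rational corners meets $E$ only at $(a,b)$. By the Tarski--Seidenberg principle~\cite{BCR98}, the box contains a point of $E$ with algebraic coordinates. So $a$ is algebraic, which is again a contradiction.\qed

\end{document}
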